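\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hyp}{\mathbb H}
\newcommand{\calO}{\mathcal O}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\M}{\mathrm M}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tG}{\widetilde G}

\title{Infinitely many isospectral Anosov flows on one manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

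\begin{document}

\begin{abstract}
For every $m\geq 3$ we construct a closed manifold of dimension $4m+3$ that carries infinitely many volume preserving Anosov flows with stable and unstable dimensions $2m+1$. No two of them are orbit equivalent, even in finite covers. Nevertheless, they all have the same periods, linearized return maps, zeta function and resonances.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a nowhere vanishing vector field on a closed Riemannian manifold $N$. Its flow $\Phi^t$ is \emph{Anosov} if $D\Phi^t$ preserves a decomposition $TN=E^s\oplus\R X\oplus E^u$ and, for some $C,\lambda>0$ and all $t\geq0$,
$$\|D\Phi^t|_{E^s}\|\leq Ce^{-\lambda t}\quad\text{and}\quad\|D\Phi^{-t}|_{E^u}\|\leq Ce^{-\lambda t}.$$

By structural stability, a closed manifold carries at most countably many Anosov flows up to orbit equivalence. The \emph{finiteness problem} asks whether it carries only finitely many. In dimension three the number can be arbitrarily large \cite{BBY,bowden-mann,clay-pinsky}. It is finite on hyperbolic $3$-manifolds, by recent work of Bowden--Colin \cite{bowden-colin} and Gabai--Li \cite{gabai-li}; see \cite{barthelme-paulet} for graph manifolds.

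The first infinite families were found by Fenley--Mann--Potrie \cite{FMP}, on products of a hyperbolic $3$-manifold with a circle. They belong to a new class of flows, built from Cannon--Thurston maps, in which $\dim E^s\neq\dim E^u$. All earlier examples other than suspensions have $\dim E^s=\dim E^u$. To our knowledge, the finiteness problem has remained open for flows with this property, and in every odd dimension greater than three.

There is also a weaker form of the problem, in which one fixes the periods of the closed orbits as well as the manifold. This is the dynamical version of the finiteness question for isospectral sets. Vign\'eras \cite{vigneras} and Sunada \cite{sunada} constructed non-isometric hyperbolic surfaces with the same length spectrum, but such families are finite by a theorem of McKean \cite{mckean}. De la Llave \cite{llave} constructed Anosov diffeomorphisms with the same periodic data that are not smoothly conjugate, but they are topologically conjugate.

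We show that finiteness fails for flows with $\dim E^s=\dim E^u$, and that it fails even in the weaker form. Our flows are fibrewise Anosov flows in the sense of \cite{BBGRH}, obtained as follows.

\begin{construction}\label{construction}
Let $\tG$ be the universal cover of $\SL(2,\R)$, let $d_t\in\tG$ be the one-parameter subgroup covering $\mathrm{diag}(e^{t/2},e^{-t/2})$, and let $\Pi<\tG$ be a cocompact lattice. Let $\rho$ be a representation of $\Pi$ on a real vector space $V$ that preserves a lattice $\Lambda$. The group $\Lambda\rtimes_\rho\Pi$ acts on $\tG\times V$ by
$$(\ell,\gamma).(g,v)=(\gamma g,\rho(\gamma)v+\ell).$$
The quotient is a torus bundle over $\Pi\backslash\tG$, and the flow $(g,v)\mapsto(gd_t,v)$ descends to it.
\end{construction}

Tomter \cite{tomter} obtained algebraic Anosov flows in this way, by letting a group of unit quaternions act by left multiplication. We combine this action with right multiplication by unipotent matrices, chosen so that the centre of $\Pi$ acts with infinite order.

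\begin{theorem}\label{theorem: main}
For every $m\geq3$ there is a closed aspherical real-analytic manifold $N$ of dimension $4m+3$, and an infinite family of real-analytic Anosov flows on $N$, with the following properties.
\begin{enumerate}
\item The flows are transitive and preserve a common volume form. Their stable and unstable distributions are real-analytic, orientable, and of dimension $2m+1$.
\item No two of the flows are orbit equivalent, even after lifting to finite covers.
\item For any two of the flows there is a bijection between their closed orbits such that the flows are real-analytically conjugate near corresponding orbits. Corresponding orbits have the same class in $H_1(N;\R)$.
\end{enumerate}
\end{theorem}

The conjugacies in (3) preserve time, which gives the following.

\begin{corollary}\label{coro: spectra}
The flows of Theorem \ref{theorem: main} have the same periods, counted with multiplicity, and corresponding orbits have conjugate linearized Poincar\'e maps. The flows have the same Ruelle zeta function, and the same Pollicott--Ruelle resonances with the same multiplicities.
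\end{corollary}

The flows differ from each other by twists along the circle fibres of the base. Such twists appear in the work of Barbot--Fenley \cite{barbot-fenley} on finite covers of geodesic flows. We choose them so that they change the monodromy of each single loop by a conjugation, although no one conjugation works for all loops. This is the idea behind the almost inner automorphisms that Gordon and Wilson \cite{gordon-wilson} used to construct isospectral nilmanifolds.

Section \ref{section: preliminaries} contains definitions and describes the base. We construct the representations in Section \ref{section: representations}, and prove Theorem \ref{theorem: main} and Corollary \ref{coro: spectra} in Section \ref{section: flows}.

\section{Preliminaries}\label{section: preliminaries}

\subsection{Anosov flows and periodic data}

\begin{definition}
Two flows are \emph{orbit equivalent} if some homeomorphism maps the orbits of one onto the orbits of the other. They are \emph{commensurable} if their lifts to some connected finite covers are orbit equivalent.
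\end{definition}

We do not ask an orbit equivalence to respect the direction of time.

\begin{definition}
Let $o,o'$ be closed orbits of real-analytic vector fields $X,X'$. The flows are \emph{real-analytically conjugate near $o$ and $o'$} if there is a real-analytic diffeomorphism between neighbourhoods of $o$ and $o'$ that sends $o$ to $o'$ and $X$ to $X'$.
\end{definition}

For a closed orbit $o$ of an Anosov flow, let $T_o$ be its least period and $\mathcal P_o$ its linearized Poincar\'e map. For $\mathrm{Re}\,z$ large, the Ruelle zeta function and the dynamical determinant are
$$\zeta(z)=\prod_o(1-e^{-zT_o}),\qquad \mathcal D(z)=\exp\Big(-\sum_o\sum_{n\geq1}\frac{e^{-znT_o}}{n\,|\det(\Id-\mathcal P_o^{-n})|}\Big).$$
We use the following theorem only for the last assertion of Corollary \ref{coro: spectra}.

\begin{theorem}[\cite{GLP,dyatlov-zworski}]\label{theorem: resonances}
For a $C^\infty$ Anosov flow with orientable stable and unstable distributions, $\mathcal D$ extends to an entire function. Its zeros, with multiplicity, are the Pollicott--Ruelle resonances of $-X$ acting on functions.
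\end{theorem}

\subsection{A quaternion algebra and a circle bundle}

Let $G=\SL(2,\R)$, and put
$$I=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad J=\begin{pmatrix}\sqrt3&0\\0&-\sqrt3\end{pmatrix},\qquad \calO=\Z+\Z I+\Z J+\Z IJ.$$
Then $I^2=-1$, $J^2=3$ and $IJ=-JI$. So $\calO$ is a lattice in $\M_2(\R)$ and an order in the quaternion algebra $\left(\frac{-1,3}{\Q}\right)$. This is a division algebra, since descent modulo $3$ shows that its norm form $x_0^2+x_1^2-3x_2^2-3x_3^2$ has no nontrivial rational zero. Hence $\calO\cap G$ is a cocompact lattice in $G$ \cite[Theorem 8.1.2]{maclachlan-reid}.

Fix a torsion free subgroup $\Gamma<\calO\cap G$ of finite index. It embeds in $\PSL(2,\R)$, its nontrivial elements are hyperbolic, and $\Sigma=\Gamma\backslash\hyp^2$ is a closed surface of genus $\kappa\geq2$. Every finite index subgroup of $\Gamma$ is Zariski dense in $G$, and in particular spans $\M_2(\R)$.

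Write $g\mapsto\bar g$ for the projection $\tG\to G$, and let $\Pi$ be the preimage of $\Gamma$. Let $r_t\in\tG$ be the one-parameter subgroup covering $\mathrm{SO}(2)$, parametrized so that the central element $h=r_1$ generates the kernel of $\tG\to G$. The manifold $M=\Pi\backslash\tG=\Gamma\backslash G$ is a fibrewise double cover of $T^1\Sigma$. It is a circle bundle over $\Sigma$ with Euler number $\pm(\kappa-1)$, so
\begin{equation}\label{equation: presentation}
\Pi=\Big\langle a_1,b_1,\dots,a_\kappa,b_\kappa,h\ \Big|\ h\text{ is central},\ \prod_{j=1}^\kappa[a_j,b_j]=h^\nu\Big\rangle
\end{equation}
with $\nu=\pm(\kappa-1)\neq0$. Right multiplication by $d_t$ defines an Anosov flow $\varphi^t$ on $M$ that covers the geodesic flow. Its stable and unstable distributions are spanned by left-invariant vector fields.

We call $\gamma\in\tG$ \emph{axial} if $\gamma g=gd_T$ for some $g\in\tG$ and $T\neq0$. Equivalently, $\gamma=\exp Y$ for some $Y\in\mathfrak{sl}(2,\R)$ with nonzero real eigenvalues. An element of $G$ has exactly one axial lift if its trace is greater than $2$, and none otherwise.

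\begin{lemma}\label{lemma: axial}
Let $\Pi'<\Pi$ have finite index. A homomorphism $\chi:\Pi'\to\Z$ that vanishes on the axial elements of $\Pi'$ is zero.
\end{lemma}

\begin{proof}
Let $\Gamma'$ be the image of $\Pi'$ in $\Gamma$. Lift a standard generating set of the surface group $\Gamma'$ to $\Pi'$. The Euler number is multiplicative under covers of the base, so the product of commutators of these lifts is $h^{\pm\nu[\Gamma:\Gamma']}$. Thus $\chi$ vanishes on $\Pi'\cap\langle h\rangle$.

Now let $\gamma\in\Pi'$ with $\bar\gamma\neq1$. Then $\bar\gamma^2$ has an axial lift $\gamma_0\in\Pi$, and $\gamma_0^n\in\Pi'$ for some $n\geq1$. Since $\gamma^{2n}\gamma_0^{-n}\in\Pi'\cap\langle h\rangle$, we get $2n\chi(\gamma)=\chi(\gamma_0^n)=0$.
\end{proof}

Let $\alpha,\beta,\delta:\Pi\to\Z$ be the exponent sums of $a_1,b_1,a_2$, respectively. They factor through $\Gamma$, so they are the periods of three $\Gamma$-invariant harmonic $1$-forms on $\hyp^2$. Let $W$ be the real span of these forms. We identify $\PGL(2,\R)$ with the full isometry group of $\hyp^2$.

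\begin{lemma}\label{lemma: stabilizer}
The group $\Gamma^+=\{s\in\PGL(2,\R): s^*W=W\}$ contains $\Gamma$ with finite index.
\end{lemma}

\begin{proof}
The group $\Gamma^+$ is closed and contains $\Gamma$. Its Lie algebra is invariant under $\mathrm{Ad}(\Gamma)$, so by Zariski density it is $0$ or $\mathfrak{sl}(2,\R)$. In the second case the simple group $\PSL(2,\R)$ acts on $W$ with $\Gamma$ in the kernel, and therefore acts trivially. This is impossible, because $\hyp^2$ has no nonzero invariant $1$-form. So $\Gamma^+$ is discrete, and the cocompact subgroup $\Gamma$ has finite index in it.
\end{proof}

\section{The representations}\label{section: representations}

Fix $m\geq3$. Let $V=\M_2(\R)^m$ and $\Lambda=\calO^m$, so that $V/\Lambda$ is a torus of dimension $4m$. This section proves the following claim.

\begin{claim}\label{claim: representations}
There are representations $\rho_k:\Pi\to\SL(V)$, $k\in\Z$, that preserve $\Lambda$ and have the following properties.
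\begin{enumerate}
\item For every $\gamma\in\Pi$, we have $\rho_k(\gamma)=\rho_0(\gamma h^{k\delta(\gamma)})$.
\item For every $\gamma\in\Pi$ and $k,l\in\Z$, the maps $\rho_k(\gamma)$ and $\rho_l(\gamma)$ are conjugate in $\SL(V)$.
\item If the restrictions of $\rho_k$ and $\rho_l$ to a finite index subgroup of $\Pi$ are conjugate in $\GL(V)$, then $k=l$.
\end{enumerate}
\end{claim}

\subsection{Maps to a Heisenberg group}

The field $\Q(I)\subset\M_2(\R)$ is a copy of the Gaussian rationals. Let $E_{ij}$ denote the $m\times m$ matrix units. For $x,y,z\in\Q(I)$, write
$$[x,y,z]=\Id+xE_{12}+yE_{23}+zE_{13}.$$
These matrices form a group, with
$$[x,y,z][x',y',z']=[x+x',y+y',z+z'+xy'].$$
The elements $[0,0,z]$ are central, and the commutator of $[x,y,z]$ and $[x',y',z']$ is $[0,0,xy'-x'y]$. By \eqref{equation: presentation}, we can therefore define a homomorphism $\sigma_k$ on $\Pi$ by
$$\sigma_k(a_1)=[\nu,0,0],\quad \sigma_k(b_1)=[0,1,0],\quad \sigma_k(a_2)=[I,0,k],\quad\sigma_k(h)=[0,0,1],$$
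sending the remaining generators to $\Id$. Its values have entries in $\Z[I]\subset\calO$. Checking on generators, we see that $\sigma_k(\gamma)=\sigma_0(\gamma h^{k\delta(\gamma)})$. Hence
\begin{equation}\label{equation: sigma}
\sigma_k(\gamma)=\big[\nu\alpha(\gamma)+I\delta(\gamma),\ \beta(\gamma),\ z_0(\gamma)+k\delta(\gamma)\big],
\end{equation}
where $z_0(\gamma)$ does not depend on $k$.

\begin{lemma}\label{lemma: centre}
Let $\Pi'<\Pi$ have finite index and let $\gamma\in\Pi'$. Then $\sigma_k(\gamma)$ is central in $\sigma_k(\Pi')$ if and only if $\alpha(\gamma)=\beta(\gamma)=\delta(\gamma)=0$.
\end{lemma}

\begin{proof}
The condition is sufficient by \eqref{equation: sigma}. Conversely, $\Pi'$ contains $a_1^n$ and $b_1^n$ for some $n\geq1$. If $\sigma_k(\gamma)$ commutes with their images, the commutator formula gives $\beta(\gamma)=0$ and $\nu\alpha(\gamma)+I\delta(\gamma)=0$.
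\end{proof}

\subsection{The actions on tori}

We regard an element of $V$ as a row of $m$ matrices. A matrix in $\M_2(\R)$ multiplies every entry of the row on the left, and an $m\times m$ matrix with entries in $\M_2(\R)$ multiplies the row on the right. These two operations commute. Define
\begin{equation}\label{equation: rho}
\rho_k(\gamma)v=\bar\gamma\,v\,\sigma_k(\gamma)^{-1}.
\end{equation}
This is a representation of $\Pi$ that preserves $\Lambda$. The map $v\mapsto\bar\gamma v$ is diagonalizable and the map $v\mapsto v\sigma_k(\gamma)^{-1}$ is unipotent. So they are the semisimple and unipotent parts of $\rho_k(\gamma)$ in its Jordan decomposition. In particular, the eigenvalues of $\rho_k(\gamma)$ are those of $\bar\gamma$, each repeated $2m$ times. Thus $\det\rho_k(\gamma)=1$, and $\rho_k(\gamma)$ is hyperbolic whenever $\bar\gamma\neq1$.

\begin{proof}[Proof of Claim \ref{claim: representations}]
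Part (1) follows from the same identity for $\sigma_k$, since $\bar h=1$.

For (2), if $\delta(\gamma)=0$ then $\rho_k(\gamma)=\rho_l(\gamma)$. Otherwise $x=\nu\alpha(\gamma)+I\delta(\gamma)$ is a nonzero element of the field $\Q(I)$, and we put
\begin{equation}\label{equation: q}
q=(k-l)\,\delta(\gamma)\,x^{-1}.
\end{equation}
The identity $[0,q,0][x,y,z][0,q,0]^{-1}=[x,y,z-xq]$ and \eqref{equation: sigma} show that $[0,q,0]$ conjugates $\sigma_k(\gamma)$ to $\sigma_l(\gamma)$. Hence $v\mapsto v[0,q,0]^{-1}$ conjugates $\rho_k(\gamma)$ to $\rho_l(\gamma)$.

For (3), suppose that $P\rho_k(\gamma)P^{-1}=\rho_l(\gamma)$ for all $\gamma$ in a finite index subgroup $\Pi'$. Comparing semisimple parts, we see that $P$ commutes with left multiplication by $\bar\gamma$ for all $\gamma\in\Pi'$. These matrices span $\M_2(\R)$, so $P$ is an automorphism of the free left $\M_2(\R)$-module $V$. Thus $Pv=vQ^{-1}$ for an invertible $m\times m$ matrix $Q$ with entries in $\M_2(\R)$. Comparing unipotent parts gives
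$$Q\sigma_k(\gamma)=\sigma_l(\gamma)Q,\qquad\gamma\in\Pi'.$$
Apply this to positive powers of $a_1,b_1,a_2$ that lie in $\Pi'$. We obtain
$$QE_{12}=E_{12}Q,\qquad QE_{23}=E_{23}Q,\qquad Q(IE_{12}+kE_{13})=(IE_{12}+lE_{13})Q.$$
The first equation gives $Q_{11}=Q_{22}$, $Q_{23}=0$, and $Q_{j1}=0$ for $j\neq1$. As $Q$ is invertible, $Q_{11}\neq0$. The second gives $Q_{22}=Q_{33}$. The $(1,3)$ entry of the third now reads
$$kQ_{11}=IQ_{23}+lQ_{33}=lQ_{11},$$
so $k=l$.
\end{proof}

\section{Fibrewise Anosov flows over $M$}\label{section: flows}

Apply Construction \ref{construction} to $\rho_k$. We write $\Delta_k=\Lambda\rtimes_{\rho_k}\Pi$ and $N_k=\Delta_k\backslash(\tG\times V)$, and denote the flow on $N_k$ by $\Phi_k^t$. The manifold $N_k$ is closed, real-analytic and aspherical, of dimension $4m+3$. The product of Haar measure and Lebesgue measure descends to a $\Phi_k^t$-invariant volume form. Let $\pi_k:N_k\to\Sigma$ be induced by $(g,v)\mapsto\bar g.i\in\hyp^2$.

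\subsection{Hyperbolicity and closed orbits}

We split $V$ by rows, as Zhang does for left multiplication alone in \cite[Section 4]{zhang}. Right multiplication preserves this splitting and contributes only a polynomial error.

\begin{prop}\label{prop: anosov}
The flow $\Phi_k^t$ is Anosov. Its stable and unstable distributions are real-analytic, orientable, and of dimension $2m+1$.
\end{prop}

\begin{proof}
The decomposition of $T(\tG\times V)$ into the tangent spaces of the two factors is invariant under both $\Delta_k$ and the flow. On the first summand the derivative of the flow is that of $\varphi^t$, so we only have to treat the second.

Let $V^+\subset V$ consist of the $m$-tuples of matrices whose second rows vanish, and $V^-$ of those whose first rows vanish. Both have dimension $2m$. They are invariant under right multiplication, and under left multiplication by diagonal matrices. Put
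$$V^s_g=\bar gV^+,\qquad V^u_g=\bar gV^-.$$
Then $\rho_k(\gamma)V^{s}_g=V^{s}_{\gamma g}$ and $V^s_{gd_t}=V^s_g$, and likewise for $V^u$. So these spaces define complementary real-analytic invariant subbundles of the vertical bundle of $N_k$. In the trivializations $v\mapsto\bar g^{-1}v$ the deck group acts by unipotent maps, so both subbundles are orientable.

Fix a norm $\|\cdot\|$ on $V$, and a continuous family of norms $|\cdot|_g$ on $V$ with $|\rho_k(\gamma)v|_{\gamma g}=|v|_g$. Fix a compact set $K\subset\tG$ with $\Pi K=\tG$. For $g\in K$, the norms $|v|_g$ and $\|\bar g^{-1}v\|$ are uniformly comparable.

Let $g\in K$, $v\in V^s_g$ and $t\geq0$, and write $gd_t=\gamma g'$ with $\gamma\in\Pi$ and $g'\in K$. By the \v Svarc--Milnor lemma the word length of $\gamma$ is $O(1+t)$. By the multiplication rule of the Heisenberg group, the entries of $\sigma_k(\gamma)$ are $O((1+t)^2)$. With constants independent of $g,v,t$, we get
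\begin{align*}
|v|_{gd_t}=|\bar\gamma^{-1}v\,\sigma_k(\gamma)|_{g'}
&\leq C_1\|\bar d_{-t}\,\bar g^{-1}v\,\sigma_k(\gamma)\|\\
&=C_1e^{-t/2}\|\bar g^{-1}v\,\sigma_k(\gamma)\|
\leq C_2(1+t)^2e^{-t/2}|v|_g.
\end{align*}
The lifted flow is the identity on the factor $V$, so $V^s$ is uniformly contracted. The same estimate with $d_{-t}$ in place of $d_t$ applies to $V^u$.
\end{proof}

Next we place all the flows on one manifold.

\begin{prop}\label{prop: diffeo}
There is a volume preserving real-analytic diffeomorphism $F_k:N_k\to N_0$ with $\pi_0\circ F_k=\pi_k$.
\end{prop}

\begin{proof}
Let $\psi:\hyp^2\to\R$ be a primitive of the harmonic form with periods $\delta$. It is real-analytic and satisfies $\psi(\bar\gamma.z)=\psi(z)+\delta(\gamma)$. Define
$$f_k:\tG\to\tG,\qquad f_k(g)=g\,r_{k\psi(\bar g.i)}.$$
This map translates each fibre of $\tG\to\hyp^2$ along itself. It preserves Haar measure, and its inverse is $f_{-k}$. As $r_1=h$ is central, we have $f_k(\gamma g)=\gamma h^{k\delta(\gamma)}f_k(g)$.

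By Claim \ref{claim: representations}(1), the map $(\ell,\gamma)\mapsto(\ell,\gamma h^{k\delta(\gamma)})$ is an isomorphism $\Delta_k\to\Delta_0$. The diffeomorphism $(g,v)\mapsto(f_k(g),v)$ is equivariant for this isomorphism, and it induces $F_k$.
\end{proof}

\begin{prop}\label{prop: orbits}
For all $k,l\in\Z$ there is a bijection between the closed orbits of $\Phi_k^t$ and those of $\Phi_l^t$ such that the flows are real-analytically conjugate near corresponding orbits. Corresponding orbits project to the same loop in $\Sigma$.
\end{prop}

\begin{proof}
Every closed orbit covers a closed orbit $c$ of $\varphi^t$, so we may fix $c$. Let $T$ be its least period, and choose $g\in\tG$ over a point of $c$. Then $gd_T=\gamma g$ for some $\gamma\in\Pi$. The first return map of $\Phi_k^t$ to the fibre $V/\Lambda$ over this point is the hyperbolic automorphism $A_k=\rho_k(\gamma)^{-1}$. Closed orbits over $c$ of least period $nT$ correspond to orbits of $A_k$ of least period $n$.

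The automorphism $A_k^n$ has $|\det(A_k^n-\Id)|$ fixed points. By Claim \ref{claim: representations}(2), this number does not depend on $k$. By M\"obius inversion, neither does the number of orbits of least period $n$. For each $c$ and $n$, choose any bijection between these finite sets of orbits for $k$ and for $l$. Corresponding orbits both project to $c$ traversed $n$ times.

Let $o,o'$ be corresponding orbits, passing through the images of $(g,v_0)$ and $(g,w_0)$, where $v_0,w_0\in V$. The element of $\Delta_k$ that sends $(g,v_0)$ to $(gd_{nT},v_0)$, and the element of $\Delta_l$ that sends $(g,w_0)$ to $(gd_{nT},w_0)$, are
\begin{align*}
\eta(g',v)&=\big(\gamma^ng',\ v_0+\rho_k(\gamma)^n(v-v_0)\big),\\
\eta'(g',w)&=\big(\gamma^ng',\ w_0+\rho_l(\gamma)^n(w-w_0)\big).
\end{align*}
Choose $C\in\SL(V)$ with $C\rho_k(\gamma)C^{-1}=\rho_l(\gamma)$. The map
$$(g',v)\mapsto\big(g',\ w_0+C(v-v_0)\big)$$
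commutes with the lifted flow and conjugates $\eta$ to $\eta'$. It therefore induces a real-analytic conjugacy between the flows on the covers $\langle\eta\rangle\backslash(\tG\times V)$ of $N_k$ and $\langle\eta'\rangle\backslash(\tG\times V)$ of $N_l$. This conjugacy sends the closed orbit through $(g,v_0)$ to the closed orbit through $(g,w_0)$. Since $nT$ is the least period of $o$ and $o'$, the covering maps are injective on these two compact orbits, and hence on neighbourhoods of them. This gives the conjugacy near $o$ and $o'$.
\end{proof}

\subsection{Distinguishing the flows}

Conjugation by $s\in\PGL(2,\R)$ is an automorphism of $G$, and it lifts to a unique automorphism $c_s$ of $\tG$. The automorphism $c_s$ preserves the set of axial elements, and $c_{ss'}=c_sc_{s'}$.

\begin{lemma}\label{lemma: rigidity}
Suppose that $\Phi_k^t$ and $\Phi_l^t$ are commensurable. Then there are $s\in\Gamma^+$, finite index subgroups $\Pi',\Pi''<\Pi$ with $c_s(\Pi')=\Pi''$, and $P\in\GL(V)$, such that
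$$P\rho_k(\gamma)P^{-1}=\rho_l(c_s(\gamma))\quad\text{for all }\gamma\in\Pi'.$$
\end{lemma}

\begin{proof}
An orbit equivalence between finite covers lifts to a homeomorphism of $\tG\times V$ that permutes the orbits of the lifted flow. This homeomorphism is equivariant for an isomorphism $\Theta:\Delta'\to\Delta''$ between finite index subgroups of $\Delta_k$ and $\Delta_l$. Let $p$ denote the projection of either group to $\Pi$. Put
$$\Pi'=p(\Delta'),\quad\Pi''=p(\Delta''),\quad\Lambda'=\Lambda\cap\Delta',\quad\Lambda''=\Lambda\cap\Delta''.$$

\emph{Step 1: $\Theta(\Lambda')=\Lambda''$.}
The image of $\Theta(\Lambda')$ in $\Gamma$ is an abelian normal subgroup of a closed hyperbolic surface group, so it is trivial. Thus $p\Theta$ maps $\Lambda'$ into the central subgroup $\langle h\rangle$, and so it kills $[\Delta',\Lambda']$. The latter group contains $(\rho_k(\gamma)-\Id)\Lambda'$ for every $\gamma\in\Pi'$. Taking $\bar\gamma\neq1$, we see that it has finite index in $\Lambda'$. Since $\langle h\rangle$ is torsion free, $p\Theta(\Lambda')$ is trivial. The same argument applies to $\Theta^{-1}$.

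It follows that $\Theta$ induces an isomorphism $\theta:\Pi'\to\Pi''$, and that $\Theta|_{\Lambda'}$ extends to some $P\in\GL(V)$ with
\begin{equation}\label{equation: intertwine}
P\rho_k(\gamma)P^{-1}=\rho_l(\theta(\gamma)),\qquad\gamma\in\Pi'.
\end{equation}

\emph{Step 2: $\theta=c_s|_{\Pi'}$ for some $s\in\PGL(2,\R)$.}
The trace of $\rho_k(\gamma)$ is $2m$ times that of $\bar\gamma$. By \eqref{equation: intertwine}, the absolutely irreducible representations $\gamma\mapsto\bar\gamma$ and $\gamma\mapsto\overline{\theta(\gamma)}$ of $\Pi'$ have the same character. So they are conjugate by some $s\in\PGL(2,\R)$. As $h$ is central, this means that
$$\theta(\gamma)=c_s(\gamma)h^{\chi(\gamma)}$$
for a homomorphism $\chi:\Pi'\to\Z$.

A nontrivial element $(\ell,\gamma)\in\Delta_k$ preserves an orbit of the lifted flow if and only if $\gamma$ is axial. Indeed, it preserves the orbit of $(g,v)$ exactly when $\gamma g=gd_T$ for some $T$ and $\rho_k(\gamma)v+\ell=v$. If $T=0$, these equations force the element to be trivial. If $\gamma$ is axial, then $\rho_k(\gamma)$ is hyperbolic and the second equation has a solution.

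The same holds in $\Delta_l$. Since $\Theta$ comes from an orbit equivalence, $\theta$ sends axial elements to axial elements. For axial $\gamma\in\Pi'$, both $\theta(\gamma)$ and $c_s(\gamma)$ are then axial lifts of the same element of $G$, so $\chi(\gamma)=0$. Lemma \ref{lemma: axial} gives $\chi=0$.

\emph{Step 3: $s\in\Gamma^+$.}
Taking unipotent parts in \eqref{equation: intertwine} shows that $\sigma_k(\gamma)\mapsto\sigma_l(\theta(\gamma))$ is a well-defined isomorphism $\sigma_k(\Pi')\to\sigma_l(\Pi'')$. By Lemma \ref{lemma: centre}, $\theta$ maps the common kernel of $\alpha,\beta,\delta$ in $\Pi'$ onto their common kernel in $\Pi''$.

Let $\omega\in W$ have periods $w\in\R\alpha+\R\beta+\R\delta$, and let $\Gamma'$ be the image of $\Pi'$ in $\Gamma$. The form $s^*\omega$ is harmonic and $\Gamma'$-invariant, with periods $w\circ\theta$. This homomorphism vanishes on the common kernel of $\alpha,\beta,\delta$ in $\Pi'$, so it is a real linear combination of their restrictions. A harmonic form on the closed surface $\Gamma'\backslash\hyp^2$ is determined by its periods. Hence $s^*\omega\in W$.
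\end{proof}

\begin{prop}\label{prop: finite classes}
For each $k\in\Z$ there are at most $[\Gamma^+:\Gamma]$ integers $l$ such that $\Phi_l^t$ is commensurable with $\Phi_k^t$.
\end{prop}

\begin{proof}
For each such $l$, choose $s_l\in\Gamma^+$ and $\Pi'_l<\Pi$ as in Lemma \ref{lemma: rigidity}. We show that $l\mapsto\Gamma s_l$ is injective.

Suppose that $s_{l'}=\bar\gamma_0s_l$ with $\gamma_0\in\Pi$, and let $\Pi_1=\Pi'_l\cap\Pi'_{l'}$. On $\Pi_1$, both $\rho_l\circ c_{s_l}$ and $\rho_{l'}\circ c_{s_{l'}}$ are conjugate to $\rho_k$. Moreover,
$$\rho_{l'}(c_{s_{l'}}(\gamma))=\rho_{l'}(\gamma_0)\,\rho_{l'}(c_{s_l}(\gamma))\,\rho_{l'}(\gamma_0)^{-1},\qquad\gamma\in\Pi_1.$$
So $\rho_l$ and $\rho_{l'}$ are conjugate on the finite index subgroup $c_{s_l}(\Pi_1)$ of $\Pi$. By Claim \ref{claim: representations}(3), $l=l'$.
\end{proof}

\subsection{Proofs of Theorem \ref{theorem: main} and Corollary \ref{coro: spectra}}

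\begin{proof}[Proof of Theorem \ref{theorem: main}]
By Lemma \ref{lemma: stabilizer} and Proposition \ref{prop: finite classes}, each $\Phi_k^t$ is commensurable with only finitely many of the others. So we can choose inductively an infinite set $S\subset\Z$ whose flows are pairwise incommensurable. Take $N=N_0$, with the flows
$$F_k\circ\Phi_k^t\circ F_k^{-1},\qquad k\in S.$$
Then (2) holds. Propositions \ref{prop: anosov} and \ref{prop: diffeo} give (1), since a smooth volume preserving Anosov flow on a connected manifold is ergodic \cite{anosov}, and hence transitive.

Proposition \ref{prop: orbits} gives the bijections and the local conjugacies in (3). Since $\pi_0\circ F_k=\pi_k$, corresponding orbits in $N$ have the same image under $\pi_0$. It remains to note that $\pi_0$ induces an isomorphism $H_1(N;\R)\to H_1(\Sigma;\R)$. Indeed, the kernel of $\Delta_0\to\Gamma$ is generated by $\Lambda$ and $h$. The image of $\Lambda$ in $H_1(N;\Z)$ is finite because some $\rho_0(\gamma)$ is hyperbolic, and the image of $h$ has finite order by \eqref{equation: presentation}.
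\end{proof}

\begin{proof}[Proof of Corollary \ref{coro: spectra}]
A conjugacy near two closed orbits preserves the least period, and its derivative conjugates the linearized Poincar\'e maps. So the expressions for $\zeta$ and $\mathcal D$ agree term by term for any two of the flows. The statement on resonances follows from Theorem \ref{theorem: resonances}.
\end{proof}

\begin{remark}
The generating vector fields are also homotopic through nowhere vanishing vector fields. Let $Y,R\in\mathfrak{sl}(2,\R)$ generate $d_t$ and $r_t$. On $N$, the $k$-th vector field is tangent to the factor $\tG$. In the left-invariant frame it equals $\mathrm{Ad}(r_{-k\psi})Y$ plus a multiple of $R$. It is therefore never proportional to $R$, and the straight line homotopy to $R$ has no zeros.
\end{remark}

\begin{remark}
In \eqref{equation: q} we have $|q|\leq|k-l|$. So the matrices that conjugate $\rho_k(\gamma)$ to $\rho_l(\gamma)$ can be chosen in a compact set independent of $\gamma$. For linear cocycles, it is known that a bounded conjugacy of the periodic data need not come from a cohomology; see the discussion in \cite[Section 2]{sadovskaya}.
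\end{remark}

We close with the limits of the construction. It uses at least three copies of a quaternion algebra, so it gives only the dimensions $15,19,23,\dots$. We do not know whether Theorem \ref{theorem: main} has an analogue in dimensions $7$ and $11$, or in dimensions congruent to $1$ modulo $4$.

Our bijections of closed orbits preserve real homology classes, but not free homotopy classes. In dimension three, only finitely many transitive Anosov flows can share their set of free homotopy classes of closed orbits, up to isotopy equivalence \cite{BFM}. The examples here do not decide whether that stronger marking forces finiteness in higher dimensions.

\end{document}
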